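# The sharp size of the exceptional set for stochastic Lagrangian trajectories of the 3D Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galeati proved that the stochastic Lagrangian trajectories of a Leray solution are pathwise unique for Lebesgue almost every starting point, and conjectured that this holds for every starting point. We prove that the exceptional set has zero one-dimensional Hausdorff measure. For data in $H^s$ or $L^{2+2s}$ it is $\mathcal H^{1-2s}$-null, and for data in $L^3$ it is empty. We then show that these exponents are optimal, so the conjecture is false. In particular, there is a Leray solution of the unforced equations for which the SDE has no strong solution from any point of a set of dimension one.

## 1. Introduction

Consider the Navier–Stokes equations on $\mathbb R^3$,
$$\partial_tu+u\cdot\nabla u+\nabla p=\Delta u,\qquad \operatorname{div}u=0,\qquad u|_{t=0}=u_0\in L^2_\sigma ,$$
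and, for $\varepsilon>0$ and a Brownian motion $W$, the equation
$$X_t=x+\int_0^tu_s(X_s)\,ds+\varepsilon W_t. \tag{1.1}$$

We use three classes of solutions $u$, each contained in the previous one.

* An *energy-class solution* is a distributional solution belonging to $L^\infty(0,T;L^2_\sigma)\cap L^2(0,T;H^1)$ for all $T$. No energy inequality is assumed.
* It is *suitable* if $u_t\to u_0$ in $L^2$ as $t\to0$ and the following holds, with $p=R_iR_j(u_iu_j)$, for all $t>0$ and $0\le\phi\in C_c^\infty(\mathbb R^3)$:
$$\int|u_t|^2\phi+2\int_0^t\!\!\int|\nabla u|^2\phi\le\int|u_0|^2\phi+\int_0^t\!\!\int\Big(|u|^2\Delta\phi+(|u|^2+2p)\,u\cdot\nabla\phi\Big).\tag{1.2}$$
* A *Leray solution*, as in [10, Definition 1.1], is a limit in $L^2_{\rm loc}([0,\infty);L^2)$ of solutions of Leray's mollified equations whose smooth data converge to $u_0$ in $L^2$.

The terms "weak solution" and "strong solution" always refer to (1.1).

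### Previous results

For $\varepsilon=0$ and $u_0\in H^{1/2}$, Robinson and Sadowski [17] proved uniqueness of trajectories for Lebesgue almost every $x$. For $\varepsilon>0$, Zhang and Zhao [22] constructed weak solutions from every $x$. To my knowledge, the best uniqueness results are those of Galeati [10, Theorems 1.2 and 1.3]. For Leray solutions he proved:

* uniqueness for **Lebesgue almost every** $x$, if $u_0\in L^2$ and $\varepsilon\ge0$;
* strong existence and pathwise uniqueness for **every** $x$, if $u_0\in H^{1/2}$ and $\varepsilon>0$.

He conjectured [10, Conjecture 4.11] that pathwise uniqueness holds for every $x$ and every $u_0\in L^2_\sigma$.

For general divergence-free drifts there are examples of non-uniqueness in law (Lü and Röckner [13]) and of non-existence of strong solutions (Hess-Childs and Rowan [11], Luo and Zhao [14]). Those results do not require the drift to solve the Navier–Stokes equations.

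### New results

Call $x$ *good* if, for every $\varepsilon>0$ and almost every Brownian path, (1.1) has exactly one continuous solution on $[0,\infty)$. This is path-by-path uniqueness. It implies pathwise uniqueness. Since weak solutions always exist (§2.3, Step 3), it also implies strong existence by the Yamada–Watanabe theorem. Put
$$\Sigma(u_0)=\Big\{x:\ \limsup_{r\to0}\frac1r\int_{B_r(x)}|u_0|^2>0\Big\}.$$

**Theorem 1.** *Let $u$ be an energy-class solution.*

*(a) A point $x$ is good if*
$$\lim_{r\to0}\frac1r\Big(\int_{B_r(x)}|u_0|^2+\int_0^{r^2}\!\!\int_{B_r(x)}|\nabla u|^2\Big)=0.\tag{1.3}$$
*This condition holds outside a set of zero $\mathcal H^1$ measure.*

*(b) If $u$ is suitable, in particular if it is a Leray solution, then every $x\notin\Sigma(u_0)$ is good.*

*(c) If $0\le s\le\frac12$ and $u_0\in H^s$ or $u_0\in L^{2+2s}$, then $\mathcal H^{1-2s}(\Sigma(u_0))=0$. In particular, $\Sigma(u_0)=\emptyset$ if $u_0\in L^3$.*

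**Theorem 2.** *Let $\varepsilon>0$, and let $K\subset\mathbb R$ be a nonempty compact set with*
$$\int_{\mathbb R}\log^+\frac1{\operatorname{dist}(z,K)}\,dz<\infty.\tag{1.4}$$
*There are a compactly supported $u_0\in L^2_\sigma$ and an associated Leray solution $u$, smooth for small $t>0$, with the following property. For every $x\in\{(0,0)\}\times K$, every weak solution $(X,W)$ of (1.1) and every $t>0$, the conditional law of $X|_{[0,t]}$ given $W$ is almost surely non-atomic. Hence there is no strong solution from $x$, and pathwise uniqueness fails. Moreover:*

*(a) $K$ can have Hausdorff dimension $1$, and even positive Hausdorff measure for the gauge $r\log\frac1r\,(\log\log\frac1r)^2$.*

*(b) If $0<s<\frac12$ and $0<d<1-2s$, one can have $\dim_HK=d$ and $u_0\in H^s\cap L^{2+2s}$.*

Thus the exponent $1-2s$ in Theorem 1 is optimal throughout the range. Uniqueness from every point holds for data in $H^{1/2}$ or $L^3$, and can fail in every $H^s$ with $s<\frac12$ and every $L^q$ with $q<3$.

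The datum in Theorem 2 depends on $\varepsilon$. We do not decide uniqueness in law at the exceptional points, and we do not reduce the exceptional set for $\varepsilon=0$.

### Methods and credit

Theorem 1 uses the asymmetric Lusin–Lipschitz inequality, as in [5, 6, 10]. We localize the estimate of Foias, Guillopé and Temam [9] through Duhamel's formula, in the spirit of Tao's bound on the total speed [21]. The new point is that the Lipschitz constant along a trajectory need not be integrable at $t=0$. It suffices that its integral over $[t,T]$ is $o(\log\frac1t)$, and (1.3) gives this in expectation. Part (b) follows the scaled-energy idea of Kang, Miura and Tsai [12].

For Theorem 2 we take a vortex tube whose core radius vanishes on $K$. Near $K$ the solution is asymptotic, as $t\to0$, to a Lamb–Oseen vortex of large circulation. Shear and noise then separate nearby particles faster than $\sqrt t$. This mechanism is known as shear-induced chaos [1, 7]. We establish it with the Fisher information method of Bedrossian, Blumenthal and Punshon-Smith [3] and a two-point Lyapunov function of Baxendale–Stroock type [2]. Stability of the straight vortex filament, for a different class of perturbations, is due to Bedrossian, Germain and Harrop-Griffiths [4]. We prove the stability estimate we need directly.

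Throughout, $\Pi$ is the Leray projector. Auxiliary notation is local to each section.

## 2. Proof of Theorem 1

### 2.1. Preliminary estimates

For a continuous field $v$ put
$$Lv(y)=\sup_{y'\ne y}\frac{|v(y')-v(y)|}{|y'-y|},\qquad N(v)=\|\nabla v\|_{L^{3,1}}.$$
The following facts are known ([19], [10, Proposition 2.10 and Corollary 3.3]). If $v\in L^2$ and $N(v)<\infty$, then $v\in C_0$ and
$$\|v\|_\infty+\|Lv\|_{L^{3,\infty}}\le CN(v),\qquad N(v)\le C\|\nabla v\|_2^{1/2}\|\nabla^2v\|_2^{1/2}.\tag{2.1}$$
Hölder's inequality in Lorentz spaces and the embedding $H^1\subset L^{6,2}$ give
$$\|v\cdot\nabla v\|_{L^{3/2,1}(B_r)}\le C\|\nabla v\|_{L^2(B_r)}\big(\|\nabla v\|_{L^2(B_r)}+r^{-1}\|v\|_{L^2(B_r)}\big).\tag{2.2}$$
We also have
$$N(e^{t\Delta}v)\le Ct^{-3/4}\|v\|_2,\qquad \int_0^\infty N(e^{t\Delta}\Pi f)\,dt\le C\|f\|_{L^{3/2,1}}.\tag{2.3}$$
The first bound follows from (2.1). If $|f|\le1_E$, it gives
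$$N(e^{t\Delta}\Pi f)\le Ct^{-3/4}\|e^{t\Delta/2}f\|_2\le Ct^{-3/4}\min(|E|^{1/2},t^{-3/4}|E|),$$
whose integral is $C|E|^{2/3}$. Summing over the dyadic level sets of a general $f$ proves the second bound.

Fix $T>0$, redefine $u=0$ for $t>T$, and put $f=-u\cdot\nabla u$. By (2.2), $f\in L^1_tL^{3/2,1}$. Every energy-class solution satisfies Duhamel's formula
$$u_t=e^{t\Delta}u_0+\int_0^te^{(t-s)\Delta}\Pi f_s\,ds,\qquad t\le T.$$
Hence $\int_0^TN(u_t)\,dt<\infty$. In particular $u\in L^1(0,T;C_0)$, and (1.1) makes sense for every continuous path.

### 2.2. Decomposition around a point

Translate so that $x=0$. In the rest of this section $r$ and $R$ range over $2^{\mathbb Z}$, except in the covering argument of Step 6 below. Let $Q_r=(0,r^2)\times B_r$ and
$$d(r)=r^{-1/2}\|u_0\|_{L^2(B_r)},\qquad D(r)=r^{-1/2}\|\nabla u\|_{L^2(Q_r)},\qquad A(r)=r^{-3/2}\|u\|_{L^2(Q_r)},$$
$$\alpha(r)=d(r)+r^{-1}\|f1_{Q_r}\|_{L^1_tL^{3/2,1}},\qquad \alpha^*(r)=\sum_{R\ge r}\frac rR\,\alpha(R).$$
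Note that $\sum_{R\ge1}\alpha(R)<\infty$. By (2.2),
$$\alpha\le d+CD\,(D+A).\tag{2.4}$$
Define
$$u^{\le R}_t=e^{t\Delta}(u_01_{B_R})+\int_0^te^{(t-s)\Delta}\Pi(f1_{Q_R})_s\,ds,\qquad u^R=u^{\le R}-u^{\le R/2}.$$

**Lemma 3.** *The following hold with absolute constants, where $v$ is either $u^{\le R}$ or $u^R$:*
$$\int_0^\infty\frac{N(v_t)}{R+\sqrt t}\,dt+R^{-3/2}\|v\|_{L^2((0,R^2)\times\mathbb R^3)}\le C\alpha(R),\tag{2.5}$$
$$|u^R|+R|\nabla u^R|\le C\alpha(R)/R\quad\text{on }Q_{R/4},\tag{2.6}$$
$$A(r)+\frac1r\int_0^{r^2}\|u_t\|_{L^\infty(B_r)}\,dt\le C\alpha^*(r).\tag{2.7}$$

*Proof.* Estimate (2.5) follows from Minkowski's inequality, (2.3), and $\|e^{t\Delta}\Pi f\|_2\le Ct^{-1/4}\|f\|_{3/2}$.

Up to time $R^2/4$, the datum and the force defining $u^R$ vanish on $B_{R/2}$. The $k$-th derivatives of the kernels of $e^{t\Delta}$ and $e^{t\Delta}\Pi$ are bounded by $C|y|^{-3-k}$. On $\{|y|\ge R/4\}$ this function has $L^2$ norm $CR^{-3/2-k}$ and $L^3$ norm $CR^{-2-k}$. Hölder's inequality gives (2.6).

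By (2.3), $u^{\le R}\to u$ in $L^1(0,T;C_0)$ as $R\to\infty$. Hence
$$u=u^{\le r}+\sum_{R>r}u^R\quad\text{on }(0,T)\times\mathbb R^3,\tag{2.8}$$
and the tail of the series converges locally uniformly by (2.6). To obtain (2.7), use (2.8) at level $2r$. Apply (2.5) and (2.1) to the first term, and (2.6) to the others. ∎

### 2.3. Proof of (a)

Assume (1.3), so that $d(r)+D(r)\to0$. Constants may now depend on $u,x,T,\varepsilon$.

**Step 1: $\alpha^*(r)\to0$.** We have $\alpha^*(r)=\alpha(r)+\frac12\alpha^*(2r)$. By (2.4) and (2.7), $\alpha(r)\le o(1)+o(1)\alpha^*(r)$. Thus $\alpha^*(r)\le o(1)+\frac34\alpha^*(2r)$ for small $r$, which proves the claim.

**Step 2: confinement.** By (2.7) there is $r_0$ such that
$$\int_0^{r^2}\|u_t\|_{L^\infty(B_r)}\,dt\le r/4$$
for $r\le r_0$. This also holds for all large $r$, since $u\in L^1_tL^\infty$. For these values of $r$, considering the first exit time gives
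$$t\le r^2\wedge T,\quad \sup_{[0,t]}|\varepsilon W|\le r/2\quad\Longrightarrow\quad\text{every solution of (1.1) stays in }B_r\text{ on }[0,t].\tag{2.9}$$
This applies to all continuous solutions, adapted or not.

**Step 3: a weak solution with bounded density.** Mollify $u$ in space and let $X^n$ solve the resulting SDEs. The drifts are divergence free, so Nash's argument [15] bounds the density of $X^n_t$ by $C(\varepsilon^2t)^{-3/2}$, independently of the drift. The drifts converge to $u$ in $L^1(0,T;C_0)$. Therefore the laws of $(X^n,W)$ are tight, and any limit $(X,W)$ is a weak solution with the same density bound. This construction does not use (1.3).

By (2.9) and Doob's inequality,
$$\mathbb P(X_t\notin B_r)\le Ct/r^2\qquad\text{for all }r\text{ and all }t\le T.$$
For the finitely many $r$ not covered by Step 2, use the bound for $r_0$.

Since $\|\rho\|_{L^{3/2,1}}\le C\|\rho\|_\infty^{1/3}\|\rho\|_1^{2/3}$, every Borel function $h\ge0$ satisfies
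$$\mathbb E\big[h(X_t)1_{\{(t,X_t)\notin Q_{R/8}\}}\big]\le C\|h\|_{L^{3,\infty}}\,t^{-1/2}\min(1,t/R^2)^{2/3}\le\frac{C\|h\|_{L^{3,\infty}}}{R+\sqrt t}.\tag{2.10}$$

**Step 4: stretching along $X$.** On $Q_{R/8}$, (2.6) gives
$$Lu^R_t\le C\alpha(R)R^{-2}+CR^{-1}\|u_t^R\|_\infty.$$
Off $Q_{R/8}$ we use (2.10). Together with (2.1) and (2.5), this yields
$$\mathbb E\int_0^TLu^R_t(X_t)\,dt\le C\alpha(R),\qquad \mathbb E\int_{r^2}^TLu^{\le r}_t(X_t)\,dt\le C\alpha(r).$$
Put $J(r)=\int_{r^2}^TLu_t(X_t)\,dt$. By (2.8), the subadditivity of $L$, and Step 1,
$$\mathbb EJ(r)\le C\sum_{R\ge r}\alpha(R)=o\big(\log\tfrac1r\big).$$
By Fatou's lemma, $\liminf_{r\to0}J(r)/\log\frac1r=0$ almost surely.

**Step 5: uniqueness.** Fix a sample for which this holds and $\sup_{[0,t]}|W|=o(t^{1/3})$. Let $Y$ be any continuous solution driven by the same path. By (2.9), $|X_t|,|Y_t|\le2t^{1/3}$ for small $t$. Since
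$$|u_t(X_t)-u_t(Y_t)|\le Lu_t(X_t)\,|X_t-Y_t|,$$
Grönwall's lemma gives, for small $r$,
$$\sup_{[r^2,T]}|X-Y|\le4r^{2/3}e^{J(r)}.$$
The right side tends to zero along a sequence, so $Y=X$ on $[0,T]$.

By Arzelà–Ascoli, the diameter of the solution set is upper semicontinuous in the driving path. The set of paths with exactly one solution is therefore Borel, and we have shown that it has full Wiener measure. As $T$ is arbitrary, $x$ is good.

**Step 6: the exceptional set.** We have $\mathcal H^1(\Sigma(u_0))=0$ by part (c), proved below. Let $E_\theta$ be the set where
$$\limsup_{r\to0}\frac1r\int_0^{r^2}\!\!\int_{B_r(x)}|\nabla u|^2>\theta>0.$$
Given $\ell>0$, Vitali's lemma provides disjoint balls of radii $r_i<\ell$ whose fivefold enlargements cover $E_\theta$ and for which
$$\sum_i r_i\le\theta^{-1}\int_0^{\ell^2}\|\nabla u_t\|_2^2\,dt.$$
Letting $\ell\to0$ gives $\mathcal H^1(E_\theta)=0$. ∎

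### 2.4. Proof of (b)

Suppose that $u$ is suitable and $d(r)\to0$. We must show that $D(r)\to0$. This conclusion does not depend on $T$, so we may take $T$ small. Put
$$e(r)=r^{-1/2}\sup_{t\le r^2}\|u_t\|_{L^2(B_r)}+D(r),\qquad \bar e(r)=\sup_{R\ge r}(r/R)^{1/4}e(R),$$
and define $\bar d$ from $d$ in the same way. Then $\bar d(r)\to0$. All constants in this subsection are absolute.

By (2.4), $\alpha\le d+Ce^2$. Hence (2.7) gives $A\le C(\bar d+\bar e^{\,2})$. Interpolation between $L^2$ and $H^1$ gives $\iint_{Q_r}|u|^3\le Cr^2e(r)^3$.

Split $p=p_1+p_2$, where $p_1=R_iR_j(u_iu_j1_{B_{4r}})$. The Calderón–Zygmund inequality gives $\iint_{Q_{2r}}|p_1|^{3/2}\le Cr^2e(4r)^3$. For $t\le4r^2$,
$$\operatorname{osc}_{B_{2r}}p_2(t)\le Cr\sum_{R\ge8r}R^{-4}\|u_t\|^2_{L^2(B_R)}\le Cr^{-2}\bar e(2r)^2.$$
Apply (1.2) with a cutoff equal to $1$ on $B_r$ and supported in $B_{2r}$. We may subtract a function of time from $p$. The bounds above give
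$$e(r)\le C\big(\bar d(2r)+\bar e(2r)^2+\bar e(2r)^{3/2}\big).$$
Since $\bar e(r)=\max\{e(r),2^{-1/4}\bar e(2r)\}$, there is an absolute $\theta>0$ such that
$$\bar e(2r)\le\theta\quad\Longrightarrow\quad\bar e(r)\le C\bar d(2r)+2^{-1/4}\bar e(2r).\tag{2.11}$$

Choose $r_1$ so that $\bar d(r)\le\theta/2$ and $C\bar d(r)\le(1-2^{-1/4})\theta$ for $r\le r_1$. If $T$ is small, then
$$\bar e(r_1)\le\bar d(r_1)+r_1^{-1/2}\Big(\sup_{t\le T}\|u_t-u_0\|_2+\|\nabla u\|_{L^2((0,T)\times\mathbb R^3)}\Big)\le\theta.$$
By induction, $\bar e(r)\le\theta$ for all $r\le r_1$. Then (2.11) gives $\bar e(r)\to0$, so (1.3) holds. ∎

### 2.5. Proof of (c)

If $G\in L^1(\mathbb R^3)$ and $0\le\kappa<3$, then $\int_{B_r(x)}|G|=o(r^\kappa)$ for $\mathcal H^\kappa$-almost every $x$ [8, §2.4.3]. Take $\kappa=1-2s$.

If $u_0\in L^{2+2s}$, apply this to $G=|u_0|^{2+2s}$. Hölder's inequality gives $d(r)^{2+2s}\le Cr^{-\kappa}\int_{B_r}G\to0$.

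If $u_0\in H^s$ with $s>0$, take
$$G(y)=\int\frac{|u_0(y)-u_0(y')|^2}{|y-y'|^{3+2s}}\,dy'.$$
Let $m_r$ be the mean of $u_0$ on $B_r$. Then $\int_{B_r}|u_0-m_r|^2\le Cr^{2s}\int_{B_r}G=o(r)$. It follows that $|m_r-m_{2r}|=o(1/r)$, and summation gives $|m_r|=o(1/r)$. Hence $d(r)\to0$. ∎

## 3. No strong solution at the centre of a strong vortex

Write $x=(x_h,z)\in\mathbb R^2\times\mathbb R$ and $y^\perp=(-y_2,y_1)$. The Lamb–Oseen vortex of circulation $2\pi\Gamma$ is
$$U(t,y)=\frac\Gamma t\,g\Big(\frac{|y|^2}t\Big)y^\perp,\qquad g(\rho)=\frac{1-e^{-\rho/4}}\rho=\int_0^{1/4}e^{-\lambda\rho}\,d\lambda.$$
We also regard $U$ as a horizontal field on $\mathbb R^3$. Note that $g'<0$ and $|g^{(j)}(\rho)|\le C_j(1+\rho)^{-1-j}$.

**Proposition 4.** *Let $\varepsilon>0$, and let $\Gamma$ be sufficiently large depending only on $\varepsilon$. Suppose that $0<\beta<\frac14$, $0<T_1\le1$, and $u$ is a smooth field on $(0,T_1]\times\mathbb R^3$ with*
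$$|u(t,x)|\le Ct^{-1/2}\ \text{ for all }x,\qquad |u(t,x)-U(t,x_h)|\le Ct^{-1/2+\beta}\ \text{ for }|x|\le t^{1/2-\beta}.\tag{3.1}$$
*Then, for every weak solution of (1.1) from $0$ and every $t\in(0,T_1]$, the conditional law of $X|_{[0,t]}$ given $W$ is almost surely non-atomic.*

### 3.1. A Lyapunov function

On $\mathbb R^2$ define
$$\kappa(y)=-2\Gamma g'(|y|^2),\qquad H=\kappa y_1y_2,\qquad b=-\tfrac12y+\kappa y_1^2\,y^\perp,\qquad \mathcal G=\tfrac{\varepsilon^2}2\Delta+b\cdot\nabla.$$
Then $H\to0$ at infinity, $|b|\le C(1+|y|)$, and $\operatorname{div}b=-1-2H$.

We will see that $\mathcal G$ describes the rescaled position of a particle in a frame aligned with an infinitesimal separation, and that $H-\frac12$ is the growth rate of that separation.

**Lemma 5.** *If $\Gamma$ is large, there is $\psi_0\in C_c^\infty(\mathbb R^2)$ such that $\psi=\psi_0-|y|^2$ satisfies*
$$H-\tfrac12+\mathcal G\psi\ge\tfrac12(1+|y|^2).\tag{3.2}$$

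*Proof.* Call a probability measure $\mu$ stationary if $\int\mathcal G\phi\,d\mu=0$ for all $\phi\in C_c^\infty$. By elliptic regularity and the maximum principle, it has a smooth positive density $f$ with $\frac{\varepsilon^2}2\Delta f=\operatorname{div}(bf)$. We claim that
$$\int|y|^2f\le2\varepsilon^2,\qquad \frac{\varepsilon^2}2\int\frac{|\nabla f|^2}f=1+2\int Hf.\tag{3.3}$$

For the first bound, let $\phi$ be smooth, concave and eventually constant, with $0\le\phi'\le1$. Then $\mathcal G[\phi(|y|^2)]\le\phi'(|y|^2)(2\varepsilon^2-|y|^2)$. Integrate against $f$ and let $\phi'\uparrow1$.

For the identity, take $\vartheta\in C_c^\infty(0,\infty)$ with $0\le\vartheta\le1$. Define $\Phi$ by $\Phi(0)=\Phi'(0)=0$ and $\Phi''(s)=\vartheta(s)/s$. Then
$$\tfrac{\varepsilon^2}2\Delta\Phi(f)-\operatorname{div}(b\,\Phi(f))=\tfrac{\varepsilon^2}2\,\vartheta(f)\frac{|\nabla f|^2}f+(\operatorname{div}b)\int_0^f\vartheta .$$
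Since $\Phi(f)\in L^1$ and $b$ grows at most linearly, the integral of the left side against a cutoff at radius $R$ tends to zero as $R\to\infty$. Letting then $\vartheta\uparrow1$ proves (3.3).

Next we show that $\int H\,d\mu\to\infty$ as $\Gamma\to\infty$, uniformly over stationary $\mu$. Otherwise, by (3.3), there are $\Gamma_n\to\infty$ and stationary densities $f_n$ that are tight and have $\sqrt{f_n}$ bounded in $H^1$. A subsequence converges in $L^1$ to a probability density $f_\infty$. Divide the stationary equation by $\Gamma_n$ and pass to the limit. This gives
$$y^\perp\cdot\nabla\big(g'(|y|^2)\,y_1^2f_\infty\big)=0$$
in distributions. Thus $y_1^2f_\infty$ is radial. But $\cos^{-2}$ is not integrable on the circle, so the integrability of $f_\infty$ forces $f_\infty=0$. This is a contradiction.

Put $a=2\varepsilon^2+1$, and take $\Gamma$ so large that $\int H\,d\mu>a$ for all stationary $\mu$. The function
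$$G=H-a+\min(|y|^2/2,\;a+1)$$
is continuous on the one-point compactification of $\mathbb R^2$, with $G(\infty)=1$.

Suppose that $G+\mathcal GC_c^\infty$ contains no strictly positive function. The Hahn–Banach theorem then gives a probability measure $\mu$ on the compactification that annihilates $\mathcal GC_c^\infty$ and satisfies $\int G\,d\mu\le0$. Its restriction to $\mathbb R^2$ is either zero or a multiple of a stationary measure. In both cases $\int G\,d\mu>0$, a contradiction.

Hence $G+\mathcal G\psi_0>0$ for some $\psi_0\in C_c^\infty$. Since $\mathcal G|y|^2=2\varepsilon^2-|y|^2$, this implies (3.2). ∎

### 3.2. Proof of Proposition 4

Put $t=e^\tau$ and $\xi_\tau=t^{-1/2}(X_t)_h$.

**Step 1: one-particle bounds.** By (3.1), $|X_t|\le C\sqrt t+\varepsilon|W_t|$. Hence, for small $q>0$,
$$\sup_\tau\mathbb Ee^{2q|\xi_\tau|^2}<\infty,\qquad \lim_{t_1\to0}\mathbb P\big(|X_t|\ge t^{1/2-\beta}\text{ for some }0<t\le t_1\big)=0.\tag{3.4}$$
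Remove the drift on $[t/2,t]$ by Girsanov's theorem. The second moment of the density is bounded independently of $t$. The Cauchy–Schwarz inequality therefore gives
$$\mathbb P(|\xi_\tau-y|\le\ell)\le C\ell\qquad(y\in\mathbb R^2,\ \ell>0).\tag{3.5}$$

**Step 2: two particles.** Fix $0<t_0<t_1\le T_1$ and write $\tau_i=\log t_i$. Let $X'_{t_0}$ be a copy of $X_{t_0}$, independent of everything else. For $t\ge t_0$, let $X'$ solve the SDE with the same noise $W$. The SDE is strongly well posed on $[t_0,T_1]$, and $X'$ has the same law as $X$ there. We claim that
$$\lim_{t_1\to0}\ \sup_{t_0<t_1}\mathbb P\big(|X_{t_1}-X'_{t_1}|<t_1\big)=0.\tag{3.6}$$

Define $\xi'$ from $X'$ and put $\delta=\xi-\xi'$. Let $S$ be the first $\tau\ge\tau_0$ at which
$$|\delta_\tau|\le e^{\beta\tau/2}\qquad\text{or}\qquad\max(|X_t|,|X'_t|)\ge t^{1/2-\beta}.$$
Write $\bar U=U(1,\cdot)$ and $\omega=\min(|\delta|,1)+e^{\beta\tau/2}$. The first two derivatives of $\bar U$ are bounded. Before time $S$ we therefore have, with a planar Brownian motion $B$,
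$$d\xi=\big(-\tfrac12\xi+\bar U(\xi)+O(\omega)\big)d\tau+\varepsilon\,dB,\qquad \dot\delta=-\tfrac12\delta+\nabla\bar U(\xi)\delta+O(\omega|\delta|).$$

Let $n=\delta/|\delta|$ and $y=(\xi\cdot n,\ \xi\cdot n^\perp)$, so that $|y|=|\xi|$. Since $\xi^\perp=y_1n^\perp-y_2n$,
$$\nabla\bar U(\xi)n=\Gamma g(|y|^2)\,n^\perp-\kappa y_1\xi^\perp=H(y)\,n+\big(\Gamma g(|y|^2)-\kappa y_1^2\big)n^\perp.$$
Consequently
$$\frac d{d\tau}\log|\delta|=H(y)-\tfrac12+O(\omega),\qquad \dot n=\big(\Gamma g(|y|^2)-\kappa y_1^2+O(\omega)\big)n^\perp.$$
In the equation for $y$ the terms containing $\Gamma g$ cancel, leaving
$$dy=\big(b(y)+O(\omega(1+|y|))\big)d\tau+\varepsilon\,d\tilde B.$$
Here $d\tilde B=(n\cdot dB,\ n^\perp\cdot dB)$ is again a Brownian increment.

Consider
$$F_\tau=e^{q\beta\tau/2}\,|\delta_\tau|^{-q}\,e^{-q\psi(y_\tau)}.$$
We have $|\nabla\psi|\le C(1+|y|)$. By Itô's formula and (3.2), the drift of $F$ before time $S$ is at most
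$$qF\,(1+|y|^2)\Big(\frac\beta2-\frac12+C_1q+C_1\omega\Big),$$
with $C_1$ independent of $q,t_0,t_1$. Fix $q<\frac12$ so small that (3.4) holds and $C_1q\le\frac18$. Take $t_1$ so small that $C_1t_1^{\beta/2}\le\frac18$. The drift is then nonpositive when $|\delta|\le1/(8C_1)$. Otherwise it is at most $Ce^{q\beta\tau/2}e^{2q|\xi_\tau|^2}$.

By independence and (3.5), $\mathbb E|\delta_{\tau_0}|^{-2q}\le C$. Hence $\mathbb EF_{\tau_0}\le Ct_0^{q\beta/2}$, by Cauchy–Schwarz and (3.4). Localization and Fatou's lemma now give
$$\mathbb EF_{S\wedge\tau_1}\le Ct_0^{q\beta/2}+C\int_{\tau_0}^{\tau_1}e^{q\beta\tau/2}\,d\tau\le Ct_1^{q\beta/2}.$$

Since $\psi$ is bounded above, $F_\tau\ge c>0$ whenever $|\delta_\tau|\le e^{\beta\tau/2}$. So the probability that $S\le\tau_1$ through the first stopping condition is at most $Ct_1^{q\beta/2}$. The second condition is controlled by (3.4). If $S>\tau_1$, then $|X_{t_1}-X'_{t_1}|\ge t_1^{(1+\beta)/2}\ge t_1$. This proves (3.6).

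**Step 3: conditioning on the noise.** Let $\mathcal W_{t_0}=\sigma(W_s-W_{t_0}:s\ge t_0)$. Given $\mathcal W_{t_0}$, the variables $X_{t_1}$ and $X'_{t_1}$ are independent, with common law $\mu_{t_0}=\operatorname{Law}(X_{t_1}\mid\mathcal W_{t_0})$.

Let $t_0\downarrow0$ along a sequence. Then $\mathcal W_{t_0}$ increases to $\sigma(W)$. By martingale convergence, $\mu_{t_0}$ almost surely converges weakly to $\mu=\operatorname{Law}(X_{t_1}\mid W)$. The set $\{|x-x'|<t_1\}$ is open, so the portmanteau theorem and Fatou's lemma give
$$\mathbb E\big[(\mu\otimes\mu)(\mathrm{diagonal})\big]\le\sup_{t_0<t_1}\mathbb P\big(|X_{t_1}-X'_{t_1}|<t_1\big).$$

Let $\nu=\operatorname{Law}(X|_{[0,t]}\mid W)$. For $t_1\le t$ we have $(\nu\otimes\nu)(\mathrm{diagonal})\le(\mu\otimes\mu)(\mathrm{diagonal})$. Letting $t_1\to0$ and using (3.6), we conclude that $\nu$ almost surely has no atoms. ∎

## 4. A pinched vortex tube

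Fix $\Gamma>0$, $\eta\in(0,\frac12)$ and a nonempty compact set $K\subset\mathbb R$. Put $\beta=\eta/10$. Constants may depend on these data. We use cylindrical coordinates $(r,\theta,z)$.

### 4.1. The approximate solution

Write $U(s,x_h)=\Omega_0(s,r)\,re_\theta$, where $\Omega_0=\Gamma(1-e^{-r^2/4s})/r^2$, and put
$$P(s,r)=-\int_r^\infty\Omega_0(s,r')^2\,r'\,dr'.$$
Then $\partial_sU=\Delta_hU$ and $U\cdot\nabla_hU+\nabla_hP=0$. For $j\le2$ and $k\le1$, direct differentiation gives
$$|\partial_s^j\nabla_h^kU|\le C(s+r^2)^{-\frac{1+k}2-j},\qquad |\partial_s^j\Omega_0|+|r\partial_r\partial_s^j\Omega_0|+|\partial_s^jP|\le C(s+r^2)^{-1-j}.$$

Let $\sigma(z)$ be the regularized distance to $K$ [18, Chapter VI, §2], raised to the power $2/(1-2\eta)$. Then $\sigma\in C^2(\mathbb R)$ and
$$\sigma\asymp\operatorname{dist}(z,K)^{2/(1-2\eta)},\qquad|\sigma'|\le C\sigma^{1/2+\eta},\qquad|\sigma''|\le C\sigma^{2\eta}.$$
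Let $\zeta\in C_c^\infty(\mathbb R^3)$ be radial and equal to $1$ within distance $1$ of $\{(0,0)\}\times K$. For $0\le t\le1$ define
$$V(t,x)=\zeta(x)\,U(t+\sigma(z),x_h)=\Omega\,re_\theta,\qquad \varrho=(t+\sigma(z)+r^2)^{1/2}.$$
The field $V$ is an axisymmetric pure swirl, so it is divergence free. The bounds above give
$$|V|\le C\varrho^{-1},\qquad |\nabla V|+|\Omega|+|r\partial_r\Omega|\le C\varrho^{-2},\qquad|\partial_z\Omega|+|r\partial_r\partial_z\Omega|\le C\varrho^{-3+2\eta}.\tag{4.1}$$

Consider the residual
$$f=\partial_tV-\Delta V+V\cdot\nabla V+\nabla\big(\zeta^2P(t+\sigma,r)\big).$$
It equals
$$-\zeta\big(\sigma''\partial_sU+(\sigma')^2\partial_s^2U\big)+\zeta^2\sigma'\,\partial_sP\,e_z$$
plus bounded terms containing derivatives of $\zeta$. Thus $f$ is supported in $\operatorname{supp}\zeta$ and $|f|\le C\varrho^{-3+2\eta}$. In particular,
$$\|f(t,\cdot,z)\|_{L^2(\mathbb R^2)}\le Ct^{-1+\eta}.\tag{4.2}$$

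### 4.2. Stability

**Proposition 6.** *There is $T_0\in(0,1]$ such that, for every $t_0\in(0,T_0)$, the $H^2$ solution of the Navier–Stokes equations with $u(t_0)=V(t_0)$ exists on $[t_0,T_0]$ and satisfies*
$$\|u(t)-V(t)\|_\infty\le t^{-1/2+\beta}.\tag{4.3}$$

The usual energy estimate would lose a factor $(t/t_0)^{C\Gamma}$. We avoid this loss by using axisymmetry and a bounded Fourier multiplier in $z$.

*Proof.* The local solution belongs to $C_tH^2\cap C^1_tL^2$. It is axisymmetric by uniqueness, and it continues as long as it stays bounded. Put $w=u-V$, and suppose that (4.3) holds on $[t_0,T]$ for some $T\le1$. We will show that
$$\|w(T)\|_\infty\le CT^{-1/2+\eta/8},\tag{4.4}$$
with $C$ independent of $t_0$ and $T$. Since $\beta<\eta/8$ and $w(t_0)=0$, a continuity argument then proves the proposition. Below, $\|\cdot\|$ is the $L^2(\mathbb R^3)$ norm.

**Step 1: localization in $z$.** For axisymmetric $w$,
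$$V\cdot\nabla w+w\cdot\nabla V=\mathcal Aw+r\,\partial_z\Omega\,w^ze_\theta,\qquad \mathcal Aw=(2\Omega+r\partial_r\Omega)w^re_\theta-2\Omega w^\theta e_r.$$
Hence
$$\partial_tw-\Delta w+\mathcal Aw+r\,\partial_z\Omega\,w^ze_\theta+\operatorname{div}(w\otimes w)+\nabla\pi=-\Pi f,$$
where $\pi=R_iR_j(V_iw_j+w_iV_j+w_iw_j)$.

Fix $z_*\in\mathbb R$, let $a=1-2\eta\in(0,1)$, and put
$$\chi(z)=\big(1+(z-z_*)^2/T\big)^{-a/4}.$$
Then $|\chi'|\le CT^{-1/2}\chi$ and $|\chi''|\le CT^{-1}\chi$. The weight $\chi^2$ is a Muckenhoupt $A_2$ weight on $\mathbb R^3$, with constant independent of $T$ and $z_*$. Riesz transforms are therefore uniformly bounded on $L^2(\chi^2dx)$ [20, Chapter V]. Using (4.1)–(4.3) and $\chi^2\le T^{a/2}|z-z_*|^{-a}$, we obtain
$$\|\chi\pi\|\le Ct^{-1/2}\|\chi w\|,\qquad\|\chi\Pi f\|\le C\|\chi f\|\le CT^{a/4}t^{-1+\eta}.\tag{4.5}$$

The field $\tilde w=\chi w$ solves
$$\partial_t\tilde w-\Delta\tilde w+\mathcal A\tilde w+\nabla(\chi\pi)=h+\operatorname{div}G,\qquad\operatorname{div}\tilde w=\chi'w^z,$$
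where
$$h=-\chi\Pi f+\chi''w+\chi'w^zw+\chi'\pi e_z-r\,\partial_z\Omega\,\tilde w^ze_\theta,\qquad G=-\chi\,w\otimes w-2\chi'\,w\otimes e_z.$$
Let $\lambda(t)=t^{-1+2\beta}+(tT)^{-1/2}$, so that $\int_0^T\lambda\le C$. By (4.1), (4.3) and (4.5),
$$\|h\|\le C\lambda\|\tilde w\|+CT^{a/4}t^{-1+\eta},\qquad \|G\|^2+\|\operatorname{div}\tilde w\|^2+\|\chi\pi\|\,\|\operatorname{div}\tilde w\|\le C\lambda\|\tilde w\|^2.\tag{4.6}$$

**Step 2: the stretching term.** By (4.1), there is $C_0$ with $|r^2\partial_r\Omega|^2\le C_0/(t+r^2)$. Put $\Lambda=4C_0$.

Let $v\in H^1$ be any axisymmetric field. Then
$$\|v^\theta/r\|\le\|\nabla v\|,\qquad \|v^r/r\|\le\|\partial_rv^r+v^r/r\|=\|\operatorname{div}v-\partial_zv^z\|.$$
The second inequality holds because the cross term in the square integrates to zero. Split $v=v_{\rm lo}+v_{\rm hi}$ according to whether the frequency $k$ dual to $z$ satisfies $tk^2\le\Lambda$ or not. Both parts are axisymmetric. By Plancherel's theorem in $z$,
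$$\int\frac{|v^r|^2}{t+r^2}\le\|v^r_{\rm lo}/r\|^2+\frac1t\|v_{\rm hi}\|^2\le2\|\partial_zv_{\rm lo}\|^2+2\|\operatorname{div}v\|^2+\frac1\Lambda\|\partial_zv\|^2.$$
Since $\mathcal Av\cdot v=r\,\partial_r\Omega\,v^rv^\theta$, Young's inequality gives
$$|\langle\mathcal Av,v\rangle|\le\tfrac14\|v^\theta/r\|^2+C_0\int\frac{|v^r|^2}{t+r^2}\le\tfrac12\|\nabla v\|^2+\Lambda\|\partial_zv_{\rm lo}\|^2+C\|\operatorname{div}v\|^2.\tag{4.7}$$

**Step 3: the multiplier.** Choose $0\le\varphi\in C_c^\infty(\mathbb R)$ with $\varphi=1$ on $[0,\Lambda]$. Let $M_t$ be the Fourier multiplier in $z$ with symbol
$$m(\sqrt t\,k),\qquad m(\xi)=\exp\Big(-\Lambda\int_0^{\xi^2}\varphi\Big).$$
We have $0<c\le m\le1$, and $m$ is a constant plus a $C_c^\infty$ function. Thus $M_t$ is a multiple of the identity plus convolution in $z$ with a Schwartz kernel at scale $\sqrt t$.

The operator $\mathcal A$ is multiplication by a matrix, and $\|\partial_z\mathcal A\|_\infty\le Ct^{-3/2+\eta}$ by (4.1). Therefore
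$$\|[M_t,\mathcal A]\|_{L^2\to L^2}\le C\sqrt t\,\|\partial_z\mathcal A\|_\infty\le C\lambda.\tag{4.8}$$

Put $v=M_t\tilde w$. This field is axisymmetric, and $\|v\|\asymp\|\tilde w\|$. With $D_z=-i\partial_z$, it solves
$$\partial_tv-\Delta v+\Lambda D_z^2\varphi(tD_z^2)v+\mathcal Av+\nabla M_t(\chi\pi)=M_th+\operatorname{div}M_tG-[M_t,\mathcal A]\tilde w.$$
Test this equation with $v$. The third term contributes at least $\Lambda\|\partial_zv_{\rm lo}\|^2$, which absorbs the corresponding term in (4.7). Integrate by parts in the terms containing $\pi$ and $G$, and use (4.6)–(4.8). We obtain
$$\frac d{dt}\|v\|^2\le C\lambda\|v\|^2+CT^{a/4}t^{-1+\eta}\|v\|.$$
Since $v(t_0)=0$, Grönwall's lemma gives
$$\|\chi w(T)\|\le CT^{a/4+\eta}=CT^{1/4+\eta/2},\tag{4.9}$$
uniformly in $z_*$.

**Step 4: the pointwise bound.** We have $\|u(t)\|_\infty\le Ct^{-1/2}$ on $[t_0,T]$, and $[V(t)]_{C^{1/2}}\le Ct^{-3/4}$. Recall the standard estimates
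$$[e^{s\Delta}v]_{C^{1/2}}\le C\min\big(s^{-1/4}\|v\|_\infty,[v]_{C^{1/2}}\big),\qquad[e^{s\Delta}\Pi\operatorname{div}G]_{C^{1/2}}\le Cs^{-3/4}\|G\|_\infty.$$
Duhamel's formula for $u$, started at time $\max(t_0,T/2)$, then gives $[w(T)]_{C^{1/2}}\le CT^{-3/4}$.

Average over a ball of radius $\ell\le\sqrt T$ around any point, and use (4.9) with $z_*$ the height of that point. This gives
$$\|w(T)\|_\infty\le CT^{-3/4}\ell^{1/2}+C\ell^{-3/2}T^{1/4+\eta/2}.$$
The choice $\ell=T^{1/2+\eta/4}$ proves (4.4). ∎

## 5. Proof of Theorem 2

Choose $\Gamma$ as in Proposition 4, and use the notation of Section 4. Put $u_0=V(0)$ and $\varrho_0=(\sigma+r^2)^{1/2}$. By (1.4),
$$\int_{\operatorname{supp}\zeta}\varrho_0^{-2}\le C\int_{|z|\le C}\log\big(2+1/\sigma(z)\big)\,dz<\infty.$$
By (4.1) and dominated convergence, $V(t)\to u_0$ in $L^2$. In particular $u_0\in L^2_\sigma$.

**The Leray solution.** We use Leray's compactness theorem [16, Chapter 14]. If the data converge in $L^2$ and the mollification scales tend to zero, then a subsequence of the solutions of the mollified equations converges in $L^2_{\rm loc}([0,\infty);L^2)$ to a Leray solution.

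Let $t_n\downarrow0$ with $t_n<T_0/2$, and let $u^n$ be the solution from Proposition 6 with initial time $t_n$. By weak–strong uniqueness, every Leray solution with datum $V(t_n)$ equals $u^n(t_n+\cdot)$ on $[0,T_0/2]$. Hence there is a solution $\tilde u^n$ of the mollified equations, with smooth datum and mollification scale at most $1/n$, such that
$$\|\tilde u^n(0)-V(t_n)\|_2+\|\tilde u^n-u^n(t_n+\cdot)\|_{L^2(0,T_0/2;L^2)}\le1/n.$$
A subsequence of $\tilde u^n$ converges to a Leray solution $u$ with datum $u_0$. The bound (4.3) passes to the limit on $(0,T_0/2)$. Thus $|u|\le Ct^{-1/2}$ there, and $u$ is smooth there by the classical regularity of bounded solutions.

**Non-existence of strong solutions.** Let $x_0\in\{(0,0)\}\times K$, $t\le T_0/4$ and $|x-x_0|\le t^{1/2-\beta}$. Then $\zeta(x)=1$ and
$$\sigma(z)\le Ct^{(1-2\beta)/(1-2\eta)}\le Ct^{1+\beta}.$$
Hence
$$|V(t,x)-U(t,x_h)|\le C\sigma(z)\,t^{-3/2}\le Ct^{-1/2+\beta}.$$
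After translation by $x_0$, the field $u$ satisfies (3.1) with $T_1=T_0/4$. Proposition 4 shows that the conditional laws are non-atomic for $t\le T_1$, and therefore for all $t>0$.

For a strong solution these conditional laws would be Dirac masses, so no strong solution exists. Weak solutions do exist, so pathwise uniqueness fails by the Yamada–Watanabe theorem.

**Part (a).** Let $K$ be the symmetric Cantor set whose $n$-th generation consists of $2^n$ intervals of length
$$\ell_n=\frac{2^{-n}}{(n+2)\log^2(n+2)}.$$
The integral in (1.4) equals
$$\int_0^1\big|\{\operatorname{dist}(\cdot,K)<\ell\}\big|\,\frac{d\ell}\ell\le C+C\sum_n2^n\ell_n<\infty.$$
The natural probability measure on $K$ gives an interval of length $\ell\in(\ell_{n+1},\ell_n]$ mass at most $3\cdot2^{-n}$. For small $\ell$ this is at most $C\ell\log\frac1\ell\,(\log\log\frac1\ell)^2$. The mass distribution principle proves (a).

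**Part (b).** Let $K$ be a self-similar symmetric Cantor set of dimension $d$. Then $|\{\operatorname{dist}(\cdot,K)<\ell\}|\le C\ell^{1-d}$ for $\ell\le1$, and (1.4) holds. Choose $\eta$ so small that $2s/(1-2\eta)<1-d$. Then
$$I:=\int_{\operatorname{supp}\zeta}\varrho_0^{-2-2s}\le C\int_{|z|\le C}\sigma^{-s}\,dz<\infty,$$
so $u_0\in L^{2+2s}$. The bounds of §4.1 also give
$$|u_0-V(t)|^2+t|\nabla V(t)|^2\le C\varrho_0^{-2}\min(1,t/\varrho_0^2).$$
By Plancherel's theorem,
$$\|u_0\|_{H^s}^2\le C\|u_0\|_2^2+C\int_0^1\big(\|u_0-V(t)\|_2^2+t\|\nabla V(t)\|_2^2\big)\frac{dt}{t^{1+s}}\le C\|u_0\|_2^2+CI<\infty.$$
This completes the proof. ∎
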